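\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\AFc}{\mathsf{AF}^{\mathrm{cusp}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
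\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gv}{G^\vee}
\newcommand{\Tv}{T^\vee}
\newcommand{\Gd}{G^\vee_{\mathrm{der}}}
\newcommand{\oX}{\overline{X}}

\begin{document}

\title[Unramified cusp eigenforms for reductive groups]{Unramified cusp eigenforms for reductive groups on elliptic and other curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the everywhere unramified cuspidal spectrum of a split reductive group on any curve over a finite field, outside finitely many characteristics. Starting from the restricted geometric Langlands equivalence, we show that a parameter carries at most one cusp form, and we give a necessary and sufficient condition for it to carry one. On an elliptic curve we construct cusp eigenforms by a closed formula of Deligne--Lusztig type. They form a basis when the curve is ordinary and the group has connected centre. On supersingular curves non-tempered cusp forms can occur.
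\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $X$ be a smooth projective curve over $\mathbb F_q$ and let $G$ be a split reductive group. The unramified cusp forms for $G$ are functions on the set of $G$-bundles on $X$. By V.~Lafforgue \cite{VL}, they decompose according to representations $\sigma$ of the Weil group of $X$ in the dual group $\Gv$. One would like to know which $\sigma$ occur, how often they occur, and what the corresponding functions are.

Fratila \cite{F1} gave a full answer for $\GL_n$ on an elliptic curve. The cusp eigenforms are indexed by Galois orbits of primitive characters of $\operatorname{Pic}^0(X_{\mathbb F_{q^n}})$, and each is an explicit element of the Hall algebra. In this paper we answer the first two questions for every $G$ and every curve, and we extend the explicit formula to every $G$ in genus one.

\subsection{} For groups other than $\GL_n$, a reducible parameter can carry a cusp form. Arthur's conjectures \cite{A} describe the discrete spectrum, but they do not separate its cuspidal part from its residual part. The first example is the Saito--Kurokawa lifting, where cuspidality depends on a central $L$-value \cite{PS}. M\oe glin \cite{M} studied the problem for classical groups over number fields. Kazhdan and Okounkov \cite{KO} analysed the spectrum of the unramified Borel Eisenstein series.

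\subsection{} Gaitsgory and Raskin \cite{GR} identified the unramified automorphic functions with sections of the dualizing sheaf on a union of components of the stack of parameters. By \cite{O1}, all components appear. This settles the irreducible parameters.

For the other parameters the following is known. Raskin \cite{R1} excluded the trivial one. Gaitsgory, Lafforgue and Raskin \cite{GLR,R2} introduced a filtration of automorphic functions by nilpotent orbits and related it to Arthur's multiplicity formula. They conjectured, with a proof in progress, that the Hecke-finite parts of its graded pieces live on elliptic Arthur parameters. In \cite{O2} the filtration is analysed through a quadratic local model and shown to be rational. The Ramanujan--Arthur decomposition of cusp forms is proved in \cite{O3}. Cuspidal parameters are enhanced by an Arthur $\SL_2$ in \cite{O4}, which asserts neither ellipticity nor a multiplicity formula. To our knowledge, none of these works decides which reducible parameters are cuspidal.

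\subsection{} We now describe our results; the precise statements are in Section~\ref{S:main}. Take $G$ semisimple for the moment. Let $Z$ be the centralizer of $\sigma$. Let $N$ be the $q$-eigenspace of Frobenius on $H^0(\oX,\Ad\sigma)$, and let $V$ be its generalized $1$-eigenspace on $H^1(\oX,\Ad\sigma)$. The group $Z$ has an open orbit $O$ in $N$. Each $z\in N$ defines a quadratic form $Q_z(v)=\frac12\langle z,[v,v]\rangle$ on $V$.

\begin{thm}[see Theorem~\ref{T:main}]
The space of cusp forms with parameter $\sigma$ has dimension at most one. It is nonzero if and only if the following hold:
\begin{enumerate}
\item[(a)] the points of $O$ have finite stabilizers;
\item[(b)] these stabilizers act trivially on $\det V$;
\item[(c)] $Q_z$ is degenerate for every $z\in N\setminus O$.
\end{enumerate}
\end{thm}

Conditions (a) and (b) say that $\sigma$ comes from an elliptic Arthur parameter with trivial sign character. Condition (c) is the criterion for cuspidality. It amounts to inequalities between orders of vanishing of $L$-functions. In genus one we obtain more.

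\begin{thm}[see Theorems~\ref{T:ell} and~\ref{T:DL}]
Let $X$ be an elliptic curve.
\begin{enumerate}
\item If $X$ is ordinary, the cusp eigenforms are tempered and correspond bijectively to the parameters with finite centralizer. This fails for $G_2$ on certain supersingular curves.
\item An elliptic maximal torus $T$ and a nonsingular character $\theta$ of the group of degree zero $T$-bundles give a cusp eigenform $R_{T,\theta}$, expressed in terms of $\theta$ and Green functions. If $G$ has connected centre, every tempered cusp eigenform is a multiple of one of these.
\end{enumerate}
\end{thm}

The quadratic model and the stratification by nilpotent orbits used below are not new; see \cite{Pr,R2,GLR,O2}. The bound on the multiplicity and the necessity of (a) and (b) lie close to those works. We prove the versions we need because our argument uses an explicit complex. The main new points are condition (c), the construction of a cusp form when (a)--(c) hold, and the results in genus one.

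Our proofs rely on the preprints \cite{AG1,AG2,GR,O1} and inherit their restrictions on the characteristic, whereas \cite{F1} has none. We give no closed formula for the non-tempered forms, nor for the further tempered forms that can arise when the centre is disconnected.

\subsection{} Section~\ref{S:not} fixes notation and states the results we use. Section~\ref{S:DL} defines the forms $R_{T,\theta}$, and Section~\ref{S:main} contains the main theorems. In Section~\ref{S:model} we identify cusp forms with torsion classes in the cohomology of an explicit complex, which is studied in Section~\ref{S:comp}. The theorems are proved in Section~\ref{S:proofs}. Two standard lemmas are left to the Appendix.

\section{Notations and the theorem of Gaitsgory--Raskin}\label{S:not}

\subsection{} Let $k=\mathbb F_q$ have characteristic $p$. Let $X$ be a smooth, projective, geometrically connected curve over $k$, with a chosen closed point $x_0$. Write $\oX=X_{\bar k}$, and let $W_X$ be the unramified Weil group. An element $\Fr\in W_X$ lifting geometric Frobenius has degree $1$. We fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\C$.

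Let $G$ be a split connected reductive group over $k$. Throughout, we assume the conditions of \cite[\S\S14.4.1, D.1.1]{AG1} over $\bar k$:
\begin{itemize}
\item $\Lie G$ has a nondegenerate invariant symmetric form which is nondegenerate on the centre of each Levi subalgebra;
\item Chevalley's restriction theorem holds for each Levi subgroup;
\item centralizers of semisimple elements of $\Lie G$ are Levi subgroups;
\item a nilpotent element over any extension field lies in the nilradical of a parabolic defined over that field.
\end{itemize}
For a given root datum they exclude finitely many $p$.

Let $\Xi$ be the lattice of central cocharacters of $G$, acting on $\Bun_G(k)$ by modifications at $x_0$. We write $\AFc$ for the finite-dimensional space of cusp forms on $\Bun_G(k)/\Xi$. A \emph{parameter} is a conjugacy class of continuous semisimple homomorphisms $\sigma:W_X\to\Gv$ with $\sigma(\Fr_{x_0})\in\Gd$. If $G$ is semisimple, then $\Xi=0$ and the last condition is empty.

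\subsection{} Let $\LS$ be the stack of $\Gv$-local systems with restricted variation on $\oX$, and let $\LS^{\Fr}$ be its derived Frobenius fixed locus. We use the following facts from \cite[1.4.5, 2.2.2, 24.1.4]{AG1}. The stack $\LS$ is a formal algebraic stack, with tangent complex $R\Gamma(\oX,\Ad)[1]$. The stack $\LS^{\Fr}$ is the quotient by $\Gv$ of a derived affine scheme almost of finite type, and its closed points are the semisimple Weil local systems. Let $\cA=H^0(\LS^{\Fr},\cO)$ be the excursion algebra.

\begin{thm}[\cite{GR}, \cite{AG2}, \cite{O1}]\label{T:GR}\quad
\begin{enumerate}
\item There is a union of components $\LS'\subset\LS$ and a $\QCoh(\LS)$-linear equivalence
\[
\mathbb L_G:\operatorname{Shv}_{\mathrm{Nilp}}(\Bun_G)\simeq\operatorname{IndCoh}_{\mathrm{Nilp}}(\LS')
\]
compatible with Frobenius. It takes the functor $\operatorname{Eis}_!$ to the spectral Eisenstein functor, up to shifts and a translation by $\rho(\omega_X)$. For a torus it is geometric class field theory.
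\item Taking traces of Frobenius gives an $\cA$-linear isomorphism
\[
C_c(\Bun_G(k))\simeq\Gamma((\LS')^{\Fr},\omega).
\]
The class of a compact Weil sheaf is its trace function. The algebra $\cA$ acts by the excursion operators, which include the Hecke operators.
\item $\LS'=\LS$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are in \cite[\S1]{GR}, which builds on \cite{AG2}; see also the introductions of \cite{GLR,GLiR}. Part (3) is the main theorem of \cite{O1}. Without it, Theorem~\ref{T:main} holds for $\sigma$ in $\LS'$, and the remaining parameters carry no cusp form.

A parameter $\sigma$ defines a maximal ideal $\fm_\sigma\subset\cA$. Let $\AFc_\sigma\subset\AFc$ be the corresponding generalized eigenspace, so that $\AFc=\bigoplus_\sigma\AFc_\sigma$. By a \emph{cusp eigenform} we mean an eigenvector of $\cA$ in $\AFc$, usually taken up to a scalar. A finitely supported function on $\Bun_G(k)/\Xi$ is cuspidal exactly when its Hecke translates span a finite-dimensional space \cite[\S8]{VL}. Hence
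\begin{equation}\label{E:tors}
\AFc_\sigma=\{f\in C_c(\Bun_G(k)/\Xi):\ \fm_\sigma^if=0\text{ for some }i\}.
\end{equation}

\subsection{}\label{ss:data} Fix a parameter $\sigma$. Put $\fg=\Lie\Gd$, regarded as a Weil sheaf through $\Ad\sigma$ and equipped with its Killing form. Put $\sH^i=H^i(\oX,\fg)$, with geometric Frobenius $F$.

Let $H$ and $Z$ be the centralizers in $\Gd$ of $\sigma(\pi_1(\oX))$ and of $\sigma(W_X)$. Both are reductive. We call $\sigma$ \emph{elliptic} if $Z$ is finite. The operator $F$ is semisimple on $\fh=\Lie H=\sH^0$, and we write $\fh_t$ for its $t$-eigenspace. Set
\[
\fz=\Lie Z=\fh_1,\qquad N=\fh_q,\qquad V=\bigcup_i\ker\big((F-1)^i:\sH^1\to\sH^1\big).
\]
By Poincar\'e duality $\sH^2=\fh^*(-1)$, so $(\sH^2)^F=N^*$. Duality also gives a symplectic form $(\ ,\ )$ on $\sH^1$. The cup bracket $\sH^1\times\sH^1\to\sH^2$ is symmetric, and we define
\[
Q(v,z)=Q_z(v)=\tfrac12\langle z,[v,v]\rangle=\tfrac12(zv,v)\qquad(v\in V,\ z\in N).
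\]
The form on the zero space counts as nondegenerate.

If $t$ is not a root of unity, then $Z$ has finitely many orbits in $\fh_t$. Indeed, each $z\in\fh_t$ is nilpotent and satisfies $[\fh,z]\cap\fh_t=[\fz,z]$, so $Zz$ is open in $Hz\cap\fh_t$. In particular $\dim\fh_t\le\dim\fz$, and $N$ has a unique open orbit $O$.

By \cite[VII.6]{LL} there is a Lie algebra grading $\fg=\bigoplus_{a\in\mathbb R}\fg(a)$ in which $\fg(a)$ is pure of weight $a$. Let $\nu\in\fg$ be the element acting by $a$ on $\fg(a)$. It lies in $\fz$ and is fixed by $Z$. We call $\sigma$ \emph{tempered} if $\nu=0$. By \cite[\S3.3]{D}, the eigenvalues of $F$ on $H^i(\oX,\fg(a))$ have absolute value $q^{(i+a)/2}$. Therefore
\begin{equation}\label{E:nu}
\nu\text{ acts by }0\text{ on }\fz,\quad\text{by }2\text{ on }N,\quad\text{by }-1\text{ on }V.
\end{equation}

\section{Deligne--Lusztig forms on an elliptic curve}\label{S:DL}

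In this section $X$ is an elliptic curve with origin $x_0$. We take $p$ large in terms of the root datum. More precisely, we require a faithful representation $E$ of $G$ with nondegenerate trace form on $\Lie G$, and the comparison of Green functions recalled in \S\ref{ss:green}.

\subsection{} Let $G_X$ be the smooth $G$-variety of semistable $G$-bundles of degree zero with a framing at $x_0$. For a maximal torus $T$ over $k$, the fixed locus of $T$ in $G_X$ is the abelian variety $T_X=X_*(T)\otimes\operatorname{Pic}^0$.

By \cite[Theorem~1.1]{FGL}, each $P\in G_X$ has a unique Jordan decomposition $P=P_sP_u$. Here $G_P=\operatorname{Stab}(P_s)^\circ$ is reductive of maximal rank, $P_s$ is a framed bundle for the centre of $G_P$, and the orbit closure of $P_u\in(G_P)_X$ contains the trivial bundle.

We attach a nilpotent element to $P_u$. The Fourier--Mukai transform of the vector bundle $E_P$ is a torsion sheaf on $\operatorname{Pic}^0$, whose space of sections is the fibre $E$ at $x_0$. Choose a rational function over $k$ which is a uniformizer at the origin. It acts on this space whenever the support avoids its poles. Projecting $\operatorname{End}E$ onto $\Lie G$ gives an equivariant map $\log$ from an invariant open neighbourhood of the trivial bundle to $\Lie G$.

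The differential of $\log$ at the trivial bundle is a nonzero scalar on $H^1(X,\cO)\otimes\Lie G$. Hence $\log$ is \'etale, with nilpotent value, at every point whose orbit closure contains that bundle. The same construction applies to $G_P$, using the projection of $\Lie G$ onto $\Lie G_P$ along the other root spaces.

\subsection{}\label{ss:green} Let $L$ be a connected reductive group over $k$ with a maximal torus $T$. Over the regular semisimple locus of $\Lie L$, consider the covering $\{(gT,x):g^{-1}x\in\Lie T\}$. Take the intermediate extension, without shift, of the direct image of the constant sheaf. Its trace function on nilpotent elements is the Green function $\mathsf Q^L_T$. For large $p$ it agrees with the Green function of \cite{DL}; see \cite{Sp,K}.

\begin{defin}
Let $T\subset G$ be a maximal torus over $k$ and $\theta$ a character of $T_X(k)$. For $P\in G_X(k)$ put
\begin{equation}\label{E:DL}
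R_{T,\theta}(P)=\frac1{|G_P(k)|}\sum_{\substack{g\in G(k)\\ g^{-1}P_s\in T_X(k)}}\theta(g^{-1}P_s)\,\mathsf Q^{G_P}_{gTg^{-1}}(\log P_u).
\end{equation}
This does not depend on the framing. We extend it to a $\Xi$-invariant function on $\Bun_G(k)$ which vanishes outside the translates of the semistable bundles of degree zero.
\end{defin}

The value at the trivial bundle is $\pm|G(k)|_{p'}/|T(k)|$, so $R_{T,\theta}\neq0$.

\begin{rem}
Let $G=\GL_n$ and $T(k)=\mathbb F_{q^n}^\times$. Suppose the transform of $P$ is supported at one closed point $x$ and has type $\lambda$. The Green function in \eqref{E:DL} is then $\prod_{i=1}^{l(\lambda)-1}(1-q^{i\deg x})$. Thus, up to the choice of Fourier--Mukai transform, $R_{T,\theta}$ is $n/[n]$ times the form $T_n^{\tilde\theta}$ of \cite{F1}.
\end{rem}

\subsection{} The Lang isogeny turns $\theta$ into a rank one local system $\cL_\theta$ on $T_X$. Geometric class field theory turns $\cL_\theta$ into a homomorphism $s:\pi_1(\oX)\to\Tv$. We call $\theta$ \emph{nonsingular} if no root of $\Gv$ is trivial on the image of $s$. For the torus in the remark, this is primitivity in the sense of \cite{F1}.

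Let $w$ be the element of the Weyl group $W$ through which Frobenius acts on $\Tv$. Suppose $T$ is \emph{elliptic}, that is, $X_*(T)^w=\Xi$. Then all lifts of $w$ to $\Gd$ are conjugate under $\Tv$. Sending $\Fr_{x_0}$ to such a lift extends $s$ to a parameter $\sigma_{T,\theta}$.

\section{The main results}\label{S:main}

\subsection{} The first theorem holds for a curve of any genus. We use the notation of \S\ref{ss:data}.

\begin{thm}\label{T:main}
For every parameter $\sigma$ we have $\dim\AFc_\sigma\le1$. Equality holds if and only if:
\begin{enumerate}
\item[(a)] the stabilizer $S\subset Z$ of a point of $O$ is finite;
\item[(b)] $S$ acts trivially on $\det V$;
\item[(c)] $Q_z$ is degenerate for every $z\in N\setminus O$.
\end{enumerate}
\end{thm}

We do not assume that Frobenius is semisimple on $\sH^1$.

An \emph{Arthur parameter} is a homomorphism $\psi:W_X\times\SL_2\to\Gv$ whose restriction to $W_X$ is a tempered parameter. It is \emph{elliptic} if its centralizer $S_\psi$ in $\Gd$ is finite. Put
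\[
\sigma_\psi(u)=\psi\big(u,\operatorname{diag}(q^{\deg u/2},q^{-\deg u/2})\big).
\]

\begin{prop}\label{P:transl}\quad
\begin{enumerate}
\item Condition (a) holds if and only if $\sigma=\sigma_\psi$ with $\psi$ elliptic. In that case $S=S_\psi$, and $S$ acts on $\det V$ by Arthur's sign character $\varepsilon_\psi$.
\item Assume (a) and fix $z\in O$. For a cocharacter $\lambda$ of $Z$, let $\fg_j\subset\fg$ be the subsheaf of weight $j$. Let $r_j(\lambda)$ be the order of vanishing at $t=1$ of $\det(1-tF\mid H^1(\oX,\fg_j))$. Then (c) holds if and only if
\[
\sum_j j\,r_j(\lambda)<0
\]
for every nontrivial $\lambda$ such that $\lim_{t\to0}\lambda(t)z$ exists.
\end{enumerate}
\end{prop}

\begin{cor}\label{C:temp}
The tempered cusp eigenforms correspond bijectively to the elliptic parameters. If $\sigma_\psi$ is cuspidal and not tempered, then $L(\frac12,\mu)=0$ for some irreducible constituent $\mu$ of $\Ad\psi|_{W_X}$.
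\end{cor}

\begin{rem}
Let $\Gv=\operatorname{Sp}_4$ and $\psi=\mu\oplus\mathrm{std}_{\SL_2}$, with $\mu:W_X\to\SL_2$ irreducible. Then $N$ is a line and $\dim V=\operatorname{ord}_{s=1/2}L(s,\mu)$. The theorem gives a cusp form exactly when this order is even and positive. This agrees with the criterion of \cite{PS}.
\end{rem}

\subsection{} Now let $X$ be an elliptic curve, and let $\alpha,\beta$ be the eigenvalues of Frobenius on $H^1(\oX)$.

\begin{thm}\label{T:ell}\quad
\begin{enumerate}
\item A parameter is cuspidal if and only if $\dim\fh_q=\dim\fh_1$ and
\[
\det\fh_\alpha\otimes\det\fh_\beta\simeq\det\fh_q\quad\text{as representations of }Z^\circ.
\]
\item If $X$ is ordinary, or if $\alpha=\beta$, the cuspidal parameters are exactly the elliptic ones.
\item If $\alpha+\beta=0$ and $q\equiv2\pmod3$, then $G_2$ has a non-tempered unramified cusp eigenform on $X$.
\end{enumerate}
\end{thm}

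Part (3) applies to $y^2=x^3+1$ over $\mathbb F_p$ for all large $p\equiv2\pmod 3$.

\begin{thm}\label{T:DL}
Let $p$ be as in Section~\ref{S:DL}.
\begin{enumerate}
\item If $T$ is elliptic and $\theta$ is nonsingular, then $R_{T,\theta}$ is the cusp eigenform with parameter $\sigma_{T,\theta}$.
\item The $G(k)$-conjugacy classes of such pairs correspond bijectively to the elliptic parameters which map $\pi_1(\oX)$ into a torus.
\item Suppose $G$ has connected centre, in the sense that $\Gd$ is simply connected. Then the $R_{T,\theta}$, one for each class, form a basis of the tempered cusp forms. If moreover $X$ is ordinary, they form a basis of $\AFc$.
\end{enumerate}
\end{thm}

\section{Frobenius eigenvalues and a local model}\label{S:model}

Fix $\sigma$. Put $R=\cO(\fz)^Z$, with augmentation ideal $\fm$. An element of an $R$-module is called \emph{torsion} if a power of $\fm$ kills it. Consider
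\[
K=\cO(\fz)\otimes\Omega^\bullet(V\times N),\qquad D=\iota_\xi+dQ\wedge.
\]
Here $\Omega^\bullet$ denotes polynomial differential forms, and $\iota_\xi$ is contraction with the vector field of the variable $\xi\in\fz$. Since $Q$ is invariant, $D^2=0$. Let $n=\log(F|_V)$. This nilpotent operator commutes with $Z$ and annihilates $Q$.

\begin{prop}\label{P:model}
The space $\AFc_\sigma$ is isomorphic to the torsion submodule of $H(K,D+\iota_n)^Z$.
\end{prop}

The proof occupies this section. We take $G$ semisimple until \S\ref{ss:centre}.

\subsection{} The next lemma is a local form of the model in \cite{O2}. The use of weights to obtain quadratic equations goes back to \cite{Pr}.

\begin{lemma}\label{L:quad}
Let $Y$ be the derived zero locus of the map $\sH^1\to\sH^2$, $v\mapsto\frac12[v,v]$. The formal completions of $\LS$ and of $Y/H$ along $BH$ are isomorphic. Under the isomorphism, Frobenius acts linearly by $F$ on $Y$, and by $\Ad\sigma(\Fr)$ on $H$.
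\end{lemma}

\begin{proof}
Since $H$ is reductive, the torsor $\mathrm{pt}\to BH$ extends to the completion of $\LS$, uniquely up to isomorphism. So this completion is $Y'/H$ for a formal derived scheme $Y'$ with one point, and Frobenius lifts to $Y'$.

Choose an equivariant minimal model of $Y'$. It presents $Y'$ as the derived zero locus of a formal Kuranishi map $\kappa:\sH^1\to\sH^2$, with $\kappa(v)=\frac12[v,v]$ modulo terms of order three. Frobenius is given by a formal automorphism $\Phi$ of $\sH^1$ and a formal map $\Psi:\sH^1\to\GL(\sH^2)$. They satisfy
\[
\kappa(\Phi(v))=\Psi(v)\kappa(v),\qquad d\Phi(0)=F,\qquad\Psi(0)=F.
\]
The Taylor coefficients of $F^{-1}\Phi$, $F^{-1}\Psi$ and $\kappa$ of order $m$ lie respectively in
\[
\Hom_H(\Sym^m\sH^1,\sH^1),\quad\Hom_H(\Sym^m\sH^1\otimes\sH^2,\sH^2),\quad\Hom_H(\Sym^m\sH^1,\sH^2).
\]
The element $\nu\in\fh$ acts by zero on these spaces. Hence $F$ is pure on them, of weights $1-m$, $-m$ and $2-m$.

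An equivariant substitution $v\mapsto v+c(v)$, with $c$ of degree $m\ge2$, changes the $m$-th coefficient of $F^{-1}\Phi$ by $c-F^{-1}cF$. This operator on $c$ is invertible because $1-m\ne0$. So we can make $\Phi$ linear, order by order. In the same way, changes of frame in $\sH^2$ make $\Psi$ constant. Then every coefficient of $\kappa$ is $F$-invariant, and only the quadratic one survives.
\end{proof}

\subsection{} We pass to fixed points. Let $B$ be the free commutative dg algebra on the coordinates of
\[
\xi\in\fz,\ v\in V\ \ (\text{degree }0),\qquad v'\in V,\ \eta\in N^*\ \ (\text{degree }{-1}),\qquad\eta'\in N^*\ \ (\text{degree }{-2}).
\]
Put $a=\xi+n$, where $n$ acts by zero on $N^*$. The differential is
\begin{equation}\label{E:B}
\partial v'=av,\qquad\partial\eta=\tfrac12[v,v],\qquad\partial\eta'=a\eta-[v,v'].
\end{equation}

\begin{lemma}\label{L:fixed}
The formal completions of $\LS^{\Fr}$ and of $\Spec B/Z$ along $BZ$ are isomorphic.
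\end{lemma}

\begin{proof}
Completion commutes with fibre products, so we may replace $\LS$ by $Y/H$. Its fixed locus is the quotient by $H$ of the space of triples $(g,y,\text{a path from }y\text{ to }gFy)$, with $g\in H$ and $y\in Y$. We have $\fh=\fz\oplus(F-1)\fh$. Hence $Z$ is an \'etale slice at $1$ for twisted conjugation on $H$. So we may take $g=e^\xi$, with $\xi$ a formal point of $\fz$, and divide by $Z$.

Put $\phi=e^\xi F$. The standard path object gives coordinates $v,v''\in\sH^1$ and $\eta,\eta''\in\sH^2$, with
\[
\partial\eta=\tfrac12[v,v],\qquad\partial v''=(\phi-1)v,\qquad\partial\eta''=(\phi-1)\eta-\tfrac12[v'',(\phi+1)v].
\]
The conditions $v,v''\in V$ and $\eta,\eta''\in N^*$ define a dg subscheme. Its inclusion is a quasi-isomorphism on tangent complexes, because $F-1$ is invertible on the other generalized eigenspaces. It therefore has the same completion. On this subscheme $\phi=e^a$.

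Starting from the coordinates of \eqref{E:B}, put
\[
v''=\int_0^1e^{ta}v'\,dt,\qquad b=\iint_{0\le u\le t\le1}[e^{ta}v',e^{ua}v']\,du\,dt,\qquad\eta''=\int_0^1e^{ta}\eta'\,dt-\frac b2.
\]
With $I=\int_0^1[e^{ta}v,e^{ta}v']\,dt$, one finds
\[
\partial v''=(\phi-1)v,\qquad\partial b=[v'',(\phi+1)v]-2I,\qquad\partial\int_0^1e^{ta}\eta'\,dt=(\phi-1)\eta-I.
\]
So this substitution matches the two differentials. It is $Z$-equivariant, and its linear part is unipotent. Hence it is an isomorphism of completions.
\end{proof}

\subsection{} Put $B^0=\cO(\fz\times V)$. In each degree $B$ is free of finite rank over $B^0$. Up to a shift, the dualizing complex of $\Spec B/Z$ is therefore
\[
\Hom_{B^0}(B,B^0)\otimes\det V^*,
\]
since the factors $\det\fz^*$ from $B^0$ and $\det\fz$ from $BZ$ cancel.

The variables $\eta'$, $\eta$ and $v'$ dualize to $\cO(N)$, $\Lambda N^*$ and $\Lambda V$. Moreover $\Lambda V\otimes\det V^*=\Lambda V^*$. So the direct sum of the terms of this complex is $K$. The terms $av$ and $a\eta$ in \eqref{E:B} transpose to the components of $\iota_a$ along $V$ and $N$. The terms $\frac12[v,v]$ and $[v,v']$ transpose to the components of $dQ\wedge$ along $N$ and $V$. After changing the signs of $v',\eta,\eta'$ if necessary, the differential is $D+\iota_n$.

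By \eqref{E:nu} we have $H^0(B)^Z=R$. The torsion of a finitely generated module at a maximal ideal is unchanged by completion. So Proposition~\ref{P:model} follows from Theorem~\ref{T:GR}, equation \eqref{E:tors}, Lemma~\ref{L:fixed} and Lemma~\ref{L:compl}.

\subsection{}\label{ss:centre} For reductive $G$, run the same argument with the centralizers in $\Gv$. The Lie algebra $\mathfrak c$ of the centre has weight zero, so it contributes nothing to $V$ or $N$. It adds a variable $c\in\mathfrak c$ of degree zero which does not occur in the differential, and the centre acts trivially. An element $\chi\in\Xi=X^*(\Gv)$ acts by the function $\exp(\deg(x_0)\,d\chi(c))$. Passing to the coinvariants $C_c(\Bun_G(k))_\Xi=C_c(\Bun_G(k)/\Xi)$ therefore sets $c=0$. This proves Proposition~\ref{P:model} in general.\qed

\section{Some computations}\label{S:comp}

\subsection{} Let $z\in N$. By the graded Jacobson--Morozov theorem (cf.\ \cite[\S2]{KL}), there is an $\mathfrak{sl}_2$-triple $(z,h,z^-)$ with $h\in\fz$ and $z^-\in\fh_{1/q}$. For $z=0$ we take the zero triple. The stabilizer of $z$ is $Z_z=A\ltimes U$. Here $A$ is the reductive centralizer of the triple in $Z$, the group $U$ is unipotent, and $h$ has positive weights on $\fu=\Lie U$. Put
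\[
\fa=\Lie A,\qquad C=N/[\fz,z],\qquad\gamma=\nu-h.
\]
The operator $z$ maps $V$ into the generalized $q$-eigenspace of $\sH^1$, which is dual to $V$. So the radical of $Q_z$ is $V^z=V\cap\ker z$.

\begin{lemma}\label{L:gamma}\quad
\begin{enumerate}
\item The element $\gamma$ is semisimple and lies in $\fa$. Its eigenvalues on $C$, $\fu^*$ and $(V^z)^*$ are positive. In particular $\gamma\ne0$ if $z\notin O$.
\item If $A$ is finite, then $z\in O$, $Z_z=A$, $V^z=0$ and $\nu=h$.
\item Some central element of $A$ acts on $\det(V/V^z)$ by $(-1)^{\operatorname{rk}Q_z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The semisimple elements $\nu$ and $h$ commute and act in the same way on the triple. Hence $\gamma$ is semisimple and lies in $\fa$. The weights of $h$ are $\le0$ on $C\simeq N\cap\ker\operatorname{ad}z^-$, are $>0$ on $\fu$, and are $\ge0$ on $V^z$. Together with \eqref{E:nu} this gives (1).

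If $A$ is finite, then $\gamma=0$, so the three spaces in (1) vanish. This gives (2).

For (3), take the image of $-1\in\SL_2$. The form $Q_z$ pairs the $h$-weights $j$ and $-2-j$ of $V/V^z$ perfectly. So both $\operatorname{rk}Q_z$ and the number of odd weights have the parity of the multiplicity of the weight $-1$.
\end{proof}

\subsection{} To deal with $n$ we allow an extra symmetry. Let $\fs$ be either $0$, or $\mathfrak{sl}_2$ acting on $V$, commuting with $Z$ and annihilating $Q$. Define $(K_\fs,D)$ like $(K,D)$, but with $\xi$ ranging over $\fz\times\fs$. Put
\[
M_\fs=H(K_\fs,D)^Z,\qquad M=M_0.
\]
We grade $K_\fs$ by the degree of forms plus twice the degree in $\xi$. Then $D$ has degree one.

Let $r=\dim V$. For $\omega\in K$, let $\omega^\natural(\xi,z)\in\det V^*$ be the component of $\omega$ in $\Lambda^rV^*\otimes\Lambda^0N^*$ at the point $(\xi,0,z)$. If $[\xi,z]=0$, then the vector field $\xi$ and the form $dQ$ both vanish at $(0,z)$. Thus
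\begin{equation}\label{E:ev}
(D\omega)^\natural(\xi,z)=0\quad\text{whenever }[\xi,z]=0.
\end{equation}

The next proposition is a local, explicit version of the filtration of \cite{GLR,R2,O2}. A similar contraction by weights is used in \cite{GLiR}.

\begin{prop}\label{P:filt}
The $R\otimes\cO(\fs)$-module $M_\fs$ has a finite $\fs$-stable graded filtration, with one quotient
\[
\big(\cO(\fa)\otimes\det(V/V^z)^*\big)^A\otimes\cO(\fs)
\]
for each orbit $Zz\subset N$. The top quotient belongs to $O$. If $\fs=0$ and (a) holds, the top quotient is $(\det V^*)^S$ in degree $r$, and the projection onto it is $\omega\mapsto\omega^\natural(0,z)$ for $z\in O$.
\end{prop}

\begin{proof}
Regard $K_\fs$ as a complex of free equivariant $\cO_N$-modules, with fibre $K_z$ at $z$. We first compute its invariant cohomology with supports in an orbit $Zz$ of codimension $c$.

The local cohomology of $\cO_N$ along the orbit lies in degree $c$. It has an exhaustive filtration by order of pole, whose quotients are the homogeneous bundles with fibres $\Sym^jC\otimes\det C$ for $j\ge0$. So we have to compute
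\begin{equation}\label{E:fibre}
H^{\bullet-c}(Z_z,\ K_z\otimes\Sym^jC\otimes\det C).
\end{equation}

On $K_z$ write $D=D_++D_-$, where $D_+$ is the contraction along $N$ plus $dQ_z\wedge$. Consider the degree of a form along $V$ minus its degree along $N$. This number is bounded, and $D_\pm$ changes it by $\pm1$. Hence there is a convergent spectral sequence from $H(K_z,D_+)$ to $H(K_z,D)$.

Now $D_+$ is the Koszul differential of the two linear maps $\fz\to N$, $\xi\mapsto[\xi,z]$, and $dQ_z:V\to V^*$. Therefore
\[
H(K_z,D_+)=\cO((\fa\oplus\fu)\times\fs)\otimes\Lambda C^*\otimes\Omega^\bullet(V^z)\otimes\det(V/V^z)^*.
\]
Tensor this with $\Sym^jC\otimes\det C$, and use $\Lambda C^*\otimes\det C=\Lambda C$. The element $\gamma$ is central in $\fa$. By Lemma~\ref{L:gamma}(1), all its eigenvalues on the product are $\ge0$. The eigenvalue zero occurs only for $j=0$, on the subspace
\[
\cO(\fa\times\fs)\otimes\det(V/V^z)^*.
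\]
The degrees in this subspace all have the same parity, so it survives the spectral sequence unchanged.

If $\gamma$ has nonnegative eigenvalues on a $Z_z$-module $J$, then $H^\bullet(Z_z,J)=J^A$. Indeed, this cohomology is computed by $(\Lambda\fu^*\otimes J)^A$, and $\gamma\in\fa$ is positive on $\fu^*$. So \eqref{E:fibre} vanishes for $j>0$, and for $j=0$ it is the module in the statement.

The degrees of this module are congruent to $2c+\operatorname{rk}Q_z$ modulo $2$. By Lemma~\ref{L:gamma}(3), it vanishes when the rank is odd. Every orbit thus contributes in even degrees only. Adding the orbits one at a time, starting with the closed one, we see that the long exact sequences of local cohomology break into short exact sequences. This gives the filtration.

Finally, suppose $\fs=0$, (a) holds and $z\in O$. Then $H(K_z,D)$ is a line. It is spanned by a cocycle whose leading term is a constant volume form on $V$. By \eqref{E:ev}, the map $\omega\mapsto\omega^\natural(0,z)$ identifies this line with $\det V^*$.
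\end{proof}

\subsection{} We can now remove the unipotent part of Frobenius.

\begin{lemma}\label{L:n}
The $R$-modules $H(K,D+\iota_n)^Z$ and $M$ are isomorphic.
\end{lemma}

\begin{proof}
Write $F=F_sF_u$ on $\sH^1$. The unipotent part $F_u$ is symplectic and commutes with $Z$ and $F_s$. It also commutes with $\fh$, because $F$ is semisimple on $\fh$. The Zariski closure of the group generated by $H^\circ$, $Z$ and $F_s$ is reductive, so its centralizer in $\operatorname{Sp}(\sH^1)$ is reductive too. By Jacobson--Morozov, $\log F_u$ is the image of a nilpotent element $n'\in\fs=\mathfrak{sl}_2$ under a homomorphism to the Lie algebra of this centralizer. This $\fs$ preserves $V$, commutes with $Z$ and annihilates $Q_z(v)=\frac12(zv,v)$.

By Proposition~\ref{P:filt}, $M_\fs$ is an iterated extension of free $\cO(\fs)$-modules with $\SL_2$-invariant bases. Taking invariants is exact, and $\cO(\fs)$ is flat over $\cO(\fs)^{\SL_2}$. Hence $M_\fs$ is free over $\cO(\fs)$, and
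\[
M_\fs=(M_\fs)^{\SL_2}\otimes_{\cO(\fs)^{\SL_2}}\cO(\fs).
\]
Its fibres at $n'$ and at $0$ are therefore isomorphic $R$-modules. By freeness, these fibres are the cohomology groups of the specialized complexes, namely $H(K,D+\iota_n)^Z$ and $M$.
\end{proof}

\subsection{} Assume (a), so that $\dim\fz=\dim N=:d$. Choose bases, and let $\delta(z)$ be the determinant of the map $\fz\to N$, $\xi\mapsto[\xi,z]$. It is a polynomial of degree $d$ with zero set $N\setminus O$. The next lemma says that this set is a linear free divisor in the sense of \cite{BM}.

\begin{lemma}\label{L:reduced}
The polynomial $\delta$ is square-free.
\end{lemma}

\begin{proof}
There are finitely many orbits, so a general point $z$ of a component of $N\setminus O$ has an orbit of codimension one. Then $\Lie Z_z$ is a line, and it is spanned by $\gamma$. Choose $z_1\in N$ with nonzero image in $C$. At the point $z+tz_1$, the element $\gamma$ is sent to $t[\gamma,z_1]$. The vector $[\gamma,z_1]$ has nonzero image in $C$ by Lemma~\ref{L:gamma}(1). At $t=0$, a complement of $\gamma$ in $\fz$ maps isomorphically onto $[\fz,z]$. So $\delta(z+tz_1)$ has a simple zero at $t=0$.
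\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\subsection{} By Proposition~\ref{P:model} and Lemma~\ref{L:n}, the space $\AFc_\sigma$ is isomorphic to the torsion submodule $M_{\mathrm{tor}}$ of $M$. We proceed in six steps.

Step 1: $\dim M_{\mathrm{tor}}\le1$, and equality implies (a), (b) and (c).

Step 2: conditions (a), (b) and (c) produce a nonzero torsion class.

Step 3: Proposition~\ref{P:transl} and Corollary~\ref{C:temp}.

Step 4: Theorem~\ref{T:ell}.

Step 5: $R_{T,\theta}$ is the trace function of an intersection complex.

Step 6: Theorem~\ref{T:DL}.

The first two steps prove Theorem~\ref{T:main}. We write $\Delta:N\to(\det V^*)^{\otimes2}$ for the discriminant of $Q_z$. It is a $Z$-equivariant polynomial map. Under (a), it does not vanish on $O$, by Lemma~\ref{L:gamma}(2).

\subsection{Proof of Step 1} Suppose $\fa\ne0$. Then $\fa$ contains a nonzero semisimple element, so some element of $\fm$ has nonzero restriction to $\fa$. Since $\cO(\fa)$ is a domain, the corresponding quotient in Proposition~\ref{P:filt} has no torsion. By Lemma~\ref{L:gamma}(1), this applies to every orbit other than $O$.

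Thus $M_{\mathrm{tor}}$ embeds in the top quotient. It vanishes unless (a) holds, and in that case it embeds in $(\det V^*)^S$. This proves the bound and the necessity of (a) and (b).

Now let $\omega$ be an invariant cocycle whose class is nonzero and torsion. Since $M_{\mathrm{tor}}$ is graded, we may take $\omega$ of degree $r$. Then $\omega^\natural$ does not depend on $\xi$. It is an equivariant polynomial map $N\to\det V^*$ which does not vanish on $O$. Its square is a nonzero multiple of $\Delta$ on $O$, and hence on $N$.

Let $z\notin O$, with associated element $\gamma\ne0$. Choose $f\in\fm$ with $f(\gamma)\ne0$. For large $i$ the cocycle $f^i\omega$ is a coboundary. By \eqref{E:ev} we get $f(\gamma)^i\omega^\natural(z)=0$. Hence $\Delta(z)=0$, which is (c).\qed

\subsection{Proof of Step 2}\label{ss:step2} By (b), there is a nowhere vanishing equivariant map $O\to\det V^*$. Write it as $\varpi(z)\,dv$, where $dv$ is a constant volume form on $V$. Its square is a multiple of $\Delta$. Since $N$ is normal, $\varpi$ extends to a polynomial on $N$. By (c), this polynomial vanishes on $N\setminus O$. By Lemma~\ref{L:reduced}, it is divisible by $\delta$.

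Let $\iota_1,\dots,\iota_d$ be the contractions by a basis of $\fz$, and let $\xi_1,\dots,\xi_d$ be the dual coordinates. Let $dz$ be a constant volume form on $N$. Define
\[
\omega=\frac\varpi\delta\,\iota_1\cdots\iota_d(dv\wedge dz),\qquad
\omega_i=\frac\varpi\delta\,\iota_1\cdots\widehat{\iota_i}\cdots\iota_d(dv\wedge dz).
\]
Since $Q$ is invariant, each $\iota_i$ anticommutes with $dQ\wedge$. Moreover $dQ\wedge dv\wedge dz=0$, and $D=\sum\xi_i\iota_i+dQ\wedge$ is linear over functions. It follows that
\begin{equation}\label{E:cocycle}
D\omega=0,\qquad D\omega_i=(-1)^{i-1}\xi_i\,\omega.
\end{equation}

Along $v=0$ the vector fields of $\fz$ are tangent to $N$. Hence $\omega^\natural=\pm\varpi\,dv$. By construction $\omega$ transforms under $Z$ by a character. Since $\omega^\natural$ is invariant and nonzero, this character is trivial. So $\omega$ defines a class in $M$, which is nonzero by \eqref{E:ev} applied at $\xi=0$ and $z\in O$.

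Each $f\in\fm$ lies in the ideal $(\xi_1,\dots,\xi_d)$. By \eqref{E:cocycle}, $f\omega$ is a coboundary in $K$. As $Z$ is reductive, it is also a coboundary in $K^Z$. Thus $\fm$ kills the class of $\omega$.\qed

\subsection{Proof of Step 3} Assume (a), take $z\in O$, and let $\varphi:\SL_2\to H$ integrate its triple. The elements
\[
\sigma(u)\,\varphi\big(\operatorname{diag}(q^{-\deg u/2},q^{\deg u/2})\big),\qquad u\in W_X,
\]
commute with $\varphi$. They form a parameter, which is tempered because $\nu=h$. We obtain $\psi$ with $\sigma=\sigma_\psi$ and $S_\psi=A=S$. Conversely, an elliptic $\psi$ provides a triple with $A=S_\psi$ finite, and Lemma~\ref{L:gamma}(2) gives (a).

Decompose $\fg=\bigoplus E_{\mu,m}\otimes\mu\otimes\Sym^{m-1}(\C^2)$ under $S_\psi\times W_X\times\SL_2$, with $\mu$ irreducible. By \eqref{E:nu}, only the $h$-weight $-1$ contributes to $V$. Hence
\begin{equation}\label{E:V}
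V\simeq\bigoplus_{\mu,\ m\text{ even}}E_{\mu,m}^{\oplus r(\mu)},\qquad r(\mu)=\operatorname{ord}_{s=1/2}L(s,\mu).
\end{equation}
If $\mu\not\simeq\mu^*$, their contributions to $\det V$ cancel, since $r(\mu)=r(\mu^*)$. If $\mu$ is orthogonal, then $E_{\mu,m}$ is symplectic and contributes trivially. If $\mu$ is symplectic, then $(-1)^{r(\mu)}$ is its root number. So $\det V$ is the product of the $\det E_{\mu,m}$ over even $m$ and symplectic $\mu$ of root number $-1$. This is the character $\varepsilon_\psi$ of \cite[\S8]{A}, which proves (1).

For (2), equivariance gives
\[
\Delta(\lambda(t)z)=t^{-2\sum_jj\,r_j(\lambda)}\Delta(z).
\]
If $\lambda$ is nontrivial and the limit exists, the limit is fixed by $\lambda$ and so lies outside $O$. Then (c) forces the sum to be negative. Conversely, suppose (c) fails. Then $O$ is not closed in the affine variety $\{\Delta\ne0\}$. The Hilbert--Mumford criterion gives a nontrivial $\lambda$ with a limit in this variety, and for this $\lambda$ the sum is zero.

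We turn to the corollary. If $\sigma$ is elliptic, then $\nu=0$, so $N=V=0$ and (a)--(c) hold. If $\sigma$ is tempered and cuspidal, then $N=0$, and (a) says that $Z$ is finite. If $\sigma$ is cuspidal and not tempered, then $h=\nu\ne0$, so $0\notin O$. Condition (c) at $z=0$ gives $V\ne0$, and we apply \eqref{E:V}.\qed

\subsection{Proof of Step 4} The group $\pi_1(\oX)$ is abelian, and its nontrivial characters have no cohomology. Thus $\sH^1=H^1(\oX)\otimes\fh$, and
\[
V=\fh_{1/\alpha}\oplus\fh_{1/\beta},\qquad Q_z(x,y)=\langle z,[x,y]\rangle
\]
up to a nonzero constant. The sum is external if $\alpha=\beta$.

Condition (a) means $\dim\fh_q=\dim\fh_1$; assume it. For $z\in O$ the pairing of $\fh_{1/\alpha}$ with $\fh_{1/\beta}$ is perfect, so (b) is automatic. We may take $\varpi(z)$ to be the determinant of this pairing. Its degree is $\dim\fh_\alpha$, which is at most $d$ by \S\ref{ss:data}. As in \S\ref{ss:step2}, condition (c) means that $\delta$ divides $\varpi$. Comparing degrees, it means that $\varpi$ and $\delta$ are proportional.

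The polynomials $\varpi$ and $\delta$ are semi-invariants of $Z^\circ$, with characters $\det\fh_\alpha\otimes\det\fh_\beta$ and $\det\fh_q$. Since $Z^\circ$ has a dense orbit, they are proportional exactly when these characters agree. This proves (1). It also shows that $\dim\fh_\alpha=d$ when $\sigma$ is cuspidal.

For (2), let $\sigma=\sigma_\psi$ be cuspidal. We must show that $d=0$. If $\alpha=\beta$, the pairing is alternating, so $\varpi$ is a square. As $\varpi$ is also square-free, $d=0$.

Suppose $X$ is ordinary. The geometric monodromy group is abelian and has semisimple identity component \cite[1.3.9]{D}, so it is finite. Some power of $\psi(\Fr)$ therefore centralizes $\psi$. Since $S_\psi$ is finite, $\Ad\psi(\Fr)$ has finite order. So each eigenvalue of $F$ on $\fh$ is a root of unity times a power of $q^{1/2}$. For an ordinary curve $\alpha$ is not of this form. Hence $d=\dim\fh_\alpha=0$.

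For (3), we have $\{\alpha,\beta\}=\{\pm i\sqrt q\}$. Frobenius acts on $X[3]$ with characteristic polynomial $t^2+q\equiv t^2-1$. So $\pi_1(\oX)$ has a character $\chi$ of order three which Frobenius inverts. Define $\mu:W_X\to\SL_2$ by
\[
\mu|_{\pi_1(\oX)}=\chi\oplus\chi^{-1},\qquad\mu(\Fr_{x_0})=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Let $\psi$ be the composite of $\mu\times\mathrm{id}$ with the map $\SL_2\times\SL_2\to G_2$ under which
\[
\fg=(\Sym^2\boxtimes1)\oplus(1\boxtimes\Sym^2)\oplus(\Sym^3\boxtimes\Sym^1).
\]
For $\sigma_\psi$, the three summands contribute the following eigenvalues of $F$ on $\fh$:
\[
-1;\qquad q^{-1},\,1,\,q;\qquad\pm iq^{1/2},\ \pm iq^{-1/2}.
\]
Thus $\fh_1=\C h$, and $\fh_\alpha,\fh_\beta,\fh_q$ are lines of $h$-weights $1,1,2$. By (1), this non-tempered parameter is cuspidal.\qed

\subsection{Proof of Step 5} Let $G_X^{\mathrm{reg}}\subset G_X$ be the dense open set of points whose stabilizer is a maximal torus. Consider
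\[
\widetilde G_X=\{(gT,P)\in G/T\times G_X^{\mathrm{reg}}:\ g^{-1}P\in T_X\}.
\]
The projection $\rho:\widetilde G_X\to G_X^{\mathrm{reg}}$ is defined over $k$. Over $\bar k$ it is a connected Galois covering with group $W$. Put $\tau(gT,P)=g^{-1}P$. Let $\cK$ be the intermediate extension, without shift, of $\rho_*\tau^*\cL_\theta$ to $G_X$. We claim that its trace function is \eqref{E:DL}. The argument follows Lusztig's proof of the character formula for character sheaves \cite[\S8]{Lu}.

Fix $P\in G_X(k)$ and put $L=G_P$. The bundle associated to $P$ with fibre $\Lie G/\Lie L$ is an iterated extension of nontrivial line bundles of degree zero, so it has no cohomology. Hence the map
\[
G\times L_X\to G_X,\qquad(g,y)\mapsto g(P_sy),
\]
is smooth at $(1,P_u)$. We may therefore compute the stalk of $\cK$ at $P$ on $L_X$, as the stalk at $P_u$ of an intermediate extension.

For general $y$, the stabilizer of $P_sy$ is a maximal torus of $L$. So the pullback of $\rho$ is generically a disjoint union of the analogous coverings for the pairs $(L,gTg^{-1})$. These are indexed by the cosets $Lg$ with $g^{-1}P_s\in T_X$. Only Frobenius-stable cosets contribute to the trace, and by Lang's theorem each has $|L(k)|$ rational points.

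Fix such a rational $g$ and put $T'=gTg^{-1}$. Consider the finite map from $T'_X$ to the coarse moduli space $T'_X/W_L$. Only the origin lies over the image of $P_u$. So, near $P_u$, we may replace the local system on $T'_X$ by its stalk at the origin. Frobenius acts on this stalk by $\theta(g^{-1}P_s)$.

Finally, $\log$ is equivariant and \'etale near the orbit of $P_u$, so it preserves connected stabilizers there. It therefore identifies the covering for $(L,T')$, generically, with the pullback of the covering in \S\ref{ss:green}. The coset $Lg$ thus contributes $\theta(g^{-1}P_s)\,\mathsf Q^L_{T'}(\log P_u)$. Summing over cosets gives \eqref{E:DL}.\qed

\subsection{Proof of Step 6} The idea of obtaining an eigenform from a twisted Weil structure on an Eisenstein sheaf is due to Braverman and Gaitsgory \cite[\S2.2]{BG}. Our task is to identify that structure with the one on $\cK$. This needs an argument, because $s$ can have a nontrivial stabilizer in $W$.

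Put $\sigma=\sigma_{T,\theta}$. Let $\cS$ be the component of $s$ in the stack of $\Tv$-local systems. We give it the Frobenius twisted by $w$. Then $\sigma(\Fr_{x_0})$ makes the map $\pi:\cS\to\LS$ compatible with Frobenius.

Since $\theta$ is nonsingular, the root local systems have no cohomology. Hence the stack of $B^\vee$-local systems lying over $\cS$ is $\cS$ itself, and the spectral Eisenstein functor is $\pi_*$. Moreover $H^0(\oX,\Ad s)=\Lie\Tv$ has no nonzero nilpotent element. So $\operatorname{IndCoh}_{\mathrm{Nilp}}=\QCoh$ on $\cS$ and on the component of $\LS$ containing its image.

Let $\mathbf 1\in\QCoh(\cS)$ be the structure sheaf of the closed point $B\Tv$. Up to a shift, it corresponds to $\cL_\theta$ on $\Bun_T^0$. The canonical bundle of $X$ is trivial. By Theorem~\ref{T:GR}(1) and Lemma~\ref{L:small}, the sheaf $\mathbb L_G^{-1}\pi_*\mathbf 1$ is therefore a shift of $\cK_{\bar k}$, descended to $G_X/G$ and extended by zero. The natural Weil structure on $\mathbf 1$ gives $\cK_{\bar k}$ a second Weil structure.

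\begin{lemma}
The two Weil structures on $\cK_{\bar k}$ differ by a scalar.
\end{lemma}

\begin{proof}
The Eisenstein functor gives a map
\[
H^1(T_{X,\bar k})=\Ext^1(\mathbf 1,\mathbf 1)\to\Ext^1(\cK_{\bar k},\cK_{\bar k}).
\]
Over $G_X^{\mathrm{reg}}$ it sends a class $c$ to cup product with $\tau^*c$. There it commutes with Frobenius for the first structure, because $\rho$ and $\tau$ are defined over $k$. It does so for the second, because $\pi$ and $\mathbb L_G$ are compatible with Frobenius and class field theory is functorial in the torus. So the ratio of the two structures is an automorphism $b$ of $\rho_*\tau^*\cL_\theta$ which commutes with all these cup products.

Write $b=\sum_{u\in W}b_u$, with $b_u:u^*\tau^*\cL_\theta\to\tau^*\cL_\theta$. If $b_u\ne0$, it is an isomorphism, and the commutation gives $u^*\tau^*c=\tau^*c$ for all $c$. But $\tau^*$ is injective on $H^1$, since $\widetilde G_X$ is open in $G/T\times T_X$. Also $W$ acts faithfully on $H^1(T_{X,\bar k})$. Hence $u=1$, and $b$ is a scalar on $G_X^{\mathrm{reg}}$. By intermediate extension it is a scalar everywhere.
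\end{proof}

The object $\mathbf 1$ is not compact, so we thicken it. Put $J^i=H^i(\oX)\otimes\Lie\Tv$. As in Lemma~\ref{L:quad}, now with zero bracket, we have
\[
\cS=\widehat{J^1}\times\cZ,\qquad\cZ=(0\times_{J^2}0)\times B\Tv,
\]
with Frobenius acting linearly. Let $j:\cZ\to\cS$ be the inclusion at the origin. The functor $\pi_*j_*$ is $\QCoh(\LS)$-linear, preserves compact objects and commutes with Frobenius. It therefore induces an $\cA$-linear map on traces
\begin{equation}\label{E:trace}
\Gamma(\cZ^{\Fr},\cO)\to C_c(\Bun_G(k)).
\end{equation}

The element $1$ goes to the trace function of $\mathbb L_G^{-1}\pi_*j_*\cO_\cZ$. The sheaf $j_*\cO_\cZ$ has a finite Frobenius-stable filtration with quotients $\Lambda^i(J^2)^*\otimes\mathbf 1[i]$. The factor $\det(1-F\mid(J^2)^*)$ is nonzero, because $J^2$ has weight two. By the lemma and Step 5, the image of $1$ is a nonzero multiple of the degree zero part of $R_{T,\theta}$.

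Since $F-1$ is invertible on $J^2$, we have $\cZ^{\Fr}=\Tv\sigma(\Fr_{x_0})/\Tv$. So the source of \eqref{E:trace} is $\C[X_*(T)^w]=\C[\Xi]$. Its $\Xi$-coinvariants form a line, on which $\cA$ acts by evaluation at $\sigma$. Thus $\fm_\sigma R_{T,\theta}=0$. By \eqref{E:tors} and Theorem~\ref{T:main}, the function $R_{T,\theta}$ spans $\AFc_\sigma$. This proves (1).

For (2), the parameter $\sigma_{T,\theta}$ is elliptic, because $H^\circ=\Tv\cap\Gd$ and $w$ has finitely many fixed points on this torus. Conversely, let $\sigma$ be elliptic and suppose $s=\sigma|_{\pi_1(\oX)}$ has values in $\Tv$. An automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector. Since $\fh_1=0$, the group $H^\circ$ is a torus, necessarily $\Tv\cap\Gd$. So no root is trivial on $s$, and $\sigma(\Fr_{x_0})$ normalizes $\Tv$ and maps to an elliptic element $w\in W$.

The pair $(s,w)$ is determined by $\sigma$ up to $W$-conjugacy, and it determines $\sigma$. By Lang's theorem, $w$ defines a torus $T$. Then $s$ defines a Frobenius-invariant rank one local system on $T_{X,\bar k}$, that is, a character $\theta$. Conjugating $(s,w)$ by $W$ corresponds to conjugating $(T,\theta)$ by $G(k)$. This proves (2).

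For (3), the abelian group $\pi_1(\oX)$ is topologically generated by two elements. If $\Gd$ is simply connected, centralizers of semisimple elements of $\Gv$ are connected. Two commuting semisimple elements then lie in a common torus. So (2) accounts for all elliptic parameters, and we conclude by Corollary~\ref{C:temp} and Theorem~\ref{T:ell}(2).\qed

\appendix
\section{}

\begin{lemma}\label{L:compl}
Let $\mathcal X=\Spec B/\Gamma$, where $\Gamma$ is reductive and $B$ is a connective dg algebra almost of finite type over $\C$. Let $I\subset H^0(B)$ be the ideal of a closed orbit, and put $\fm=I^\Gamma$. Then $H^i(\mathcal X,\omega)$ is finitely generated over $H^0(B)^\Gamma$. The $\fm$-adic completions of this ring and of this module depend only on the formal completion of $\mathcal X$ along the orbit.
\end{lemma}

\begin{proof}
The complex $\omega$ is bounded below and has coherent cohomology sheaves. So $H^i(\mathcal X,\omega)=J^\Gamma$ for a finitely generated equivariant $H^0(B)$-module $J$.

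By Hilbert's theorem, $\bigoplus_m(I^m)^\Gamma$ is a finitely generated algebra, and $\bigoplus_m(I^mJ)^\Gamma$ is a finite module over it. Hence the filtrations $(I^mJ)^\Gamma$ and $\fm^mJ^\Gamma$ define the same topology. The completion of $J^\Gamma$ is therefore $\varprojlim(J/I^mJ)^\Gamma$, and similarly for the ring. Finally, the completion of $J$ is a cohomology sheaf of the derived completion of $\omega$. This equals the derived completion of $R\Gamma_I\omega$, which is the dualizing complex of the formal stack.
\end{proof}

The last lemma is due to Ben-Zvi and Nadler \cite{BN}; see also \cite{F2}. We recall the argument, which works in any characteristic.

\begin{lemma}\label{L:small}
Let $X$ be an elliptic curve and let $B$ be a Borel subgroup of $G_{\bar k}$ containing $T$. The map $\Bun_B^0\to G_X/G$ is proper and small, and over $G_X^{\mathrm{reg}}$ it is the covering $\rho$.
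\end{lemma}

\begin{proof}
Saturating a degenerate reduction of degree zero would contradict semistability. So over the semistable locus $\Bun_B^0$ agrees with its Drinfeld compactification, and the map is proper. A bundle in $G_X^{\mathrm{reg}}$ has only the $|W|$ reductions of degree zero that come from its torus.

Maps between semistable vector bundles of degree zero have constant rank. Hence two reductions of degree zero of one bundle are in constant relative position along $X$. The fibre square of our map is thus the union of the stacks $\Bun^0_{B\cap uBu^{-1}}$, for $u\in W$. Each of them is smooth, connected and of dimension $0=\dim(G_X/G)$, and each meets the preimage of the regular locus. The part of the fibre square lying over the complement of that locus therefore has negative dimension. This implies smallness.
\end{proof}

\end{document}
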